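# Regularity and singularities of invariant densities for randomly switched flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study random switching between smooth vector fields in any dimension, under Hörmander's bracket condition. The invariant density is $C^k$ once each switching rate exceeds an explicit threshold, determined by the Lyapunov exponents of the corresponding single flow. At arbitrary rates, all singularities lie on extremals of the associated control system. For generic Morse–Smale systems, and hence for generic systems on orientable surfaces, the density is $C^k$ off a compact null set for every $k$. We prove two conjectures of Bakhtin, Hurth, Lawley and Mattingly and a conjecture of Benaïm and Tough. We also determine the singular support in an example of Malrieu, and exhibit planar linear systems whose density is $C^\infty$ near no point of its support.

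## 1. Introduction

Let $M$ be a closed Riemannian manifold of dimension $d$. Let $u_i$, $i\in E$, be finitely many (at least two) smooth vector fields, with flows $\varphi_i^t$. A particle follows $u_i$ and switches to $u_j$ at a smooth rate $\lambda_{ij}(x)>0$. Put $\lambda_i=\sum_{j\ne i}\lambda_{ij}$.

Let $\mu=(\mu_i)$ be any stationary probability measure, $\rho=(\rho_i)$ its density, and $K$ the union of the supports of the $\mu_i$. Compactly supported stationary measures on $\mathbb R^d$ are included: cut off the fields away from $K$ and work on a torus.

A family of vector fields satisfies the *bracket condition* at $x$ if the fields and their iterated Lie brackets span $T_xM$. For diffusions this condition gives smooth densities, but for switching it does not. Malrieu [Mal, Open question 4] asked what can be said about smoothness. Bakhtin, Hurth, Lawley and Mattingly [BHLM2] posed the problem of characterizing the singularities of generic systems and proving smoothness away from them.

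### Previous results

- The bracket condition at an accessible point gives absolute continuity [BH, BLMZ] and a lower semicontinuous density [BT1].
- Dimension one is treated in [BHM].
- Explicit conditions for $C^k$ regularity are known for two transversal fields on the 2-torus [BHLM1, BT2], and for two stable affine fields with the same linear part [BB].
- If the fields and their *first* brackets span, the density is $C^k$ for sufficiently fast switching, with no explicit threshold [BT1]. That paper conjectures that the bracket condition suffices. It also proves unboundedness when $\lambda_i+\operatorname{div}u_i\le0$ throughout a suitable invariant set.
- For two linear nodes in the plane, [BHLM2] describes where the density is bounded, apart from one conjectured case and the critical cases. It also conjectures smoothness in the interior of the support.

### General results

Our main hypothesis is:

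**(H)** For all $i\ne j$, the pair $u_i,u_j$ satisfies the bracket condition on $K$.

For two fields this is the usual Hörmander condition. For any number of fields it holds on all of $M$ for an open dense set of tuples [Lo].

For an ergodic probability measure $\nu$ of $\varphi_i$, let $\Lambda(\nu)$ be its smallest Lyapunov exponent. For an integer $k\ge0$, consider the condition

$$\int(\lambda_i+\operatorname{div}u_i)\,d\nu+k\Lambda(\nu)>0\quad\text{for every $i$ and every $\varphi_i$-ergodic $\nu$ on $K$.}\tag{$C_k$}$$

The quantity $\int\operatorname{div}u_i\,d\nu+k\Lambda(\nu)$ comes from [BT2].

**Theorem A (global regularity).** *Assume (H).*

1. *For all rates, $\mu$ has a density $\rho\in W^{s,p}$ for some $s>0$ and $p>1$.*
2. *If $(C_k)$ holds, then $\rho\in C^{k,\theta}(M)$ for some $\theta>0$.*
3. *If $(C_0)$ fails for a pair $(i,\nu)$ with $\nu(\operatorname{int}K)>0$, then $\rho_i$ is unbounded.*

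When $K=M$, boundedness, Hölder continuity and $(C_0)$ are therefore equivalent. Theorem E shows that $(C_k)$ cannot be weakened for any $k$ or $d$. We do not claim a general converse for $k\ge1$.

To locate the singularities, put $h_i(x,\xi)=\langle\xi,u_i(x)\rangle$. This function is preserved by the cotangent lift
$$\tilde\varphi_i^t(x,\xi)=(\varphi_i^tx,\ \xi\circ D\varphi_i^t(x)^{-1}).$$
An *extremal* is a continuous curve in $T^*M\setminus0$ made of finitely many arcs, each of which is a piece of an orbit of some $\tilde\varphi_i$ inside $\{h_i=0\}$. We call $i$ the *type* of the arc. These are Pontryagin's abnormal bang-bang extremals, without the maximality condition. An extremal is *bounded* if the norm of its covector is bounded. Our nondegeneracy condition is:

**(N)** No bounded extremal over $K$ is defined for all $t\in\mathbb R$.

Let $\operatorname{Sing}_k$ be the compact set of points near which $\rho$ is not $C^k$.

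**Theorem B (location of singularities).** *Assume (H), with arbitrary rates.*

1. *There is $C$ such that, for every $k$, each point of $\operatorname{Sing}_k$ is the endpoint of an extremal over $K$, defined on $(-\infty,0]$, with at most $C(k+1)$ switches.*
2. *If (N) holds, this extremal can be taken bounded.*
3. *Every $\operatorname{Sing}_k$ has measure zero in each of the following cases: (a) all the sets $\bigcap_{t\ge0}\varphi_i^t(K)$ are finite; (b) (N) holds and all the $u_i$ are Morse–Smale.*

**Theorem C (generic systems).** *In the open set of tuples of Morse–Smale fields, with the $C^\infty$ topology, a residual subset satisfies (H) and (N) over all of $M$.*

On orientable surfaces Morse–Smale fields are dense, by Peixoto's theorem [PdM]. So **for a generic system on such a surface, for all rates and all $k$, every invariant density is $C^k$ on an open dense set of full measure.**

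### Conjectures and examples

The next theorem proves the conjecture of [BT1, §2]. It does not assume (H).

**Theorem D.** *Let $D$ be a compact set, forward invariant under all the flows. Let $Q$ be an irreducible rate matrix with invariant law $\pi$, and let $\bar\varphi$ be the flow of $\bar u=\sum\pi_iu_i$. Suppose that the family $(u_i)$ satisfies the bracket condition on $D^Q=\bigcap_{t\ge0}\bar\varphi^t(D)$. For every $k$ and all sufficiently large $\lambda$, locally uniformly in $Q$, every stationary measure on $D$ for the rates $\lambda Q$ has a $C^k(M)$ density.*

In the last two theorems, $E=\{0,1\}$ and the rates are constant.

**Theorem E.** *Let $u_j(x)=A(x-j\mathbf 1)$ on $\mathbb R^d$, where $A=-\operatorname{diag}(\alpha_1,\dots,\alpha_d)$ and $\alpha_1>\dots>\alpha_d>0$.*

1. *For all rates, $\rho\in C^\infty(\operatorname{int}K)$.*
2. *$\rho\in C^k(\mathbb R^d)$ if and only if $\min(\lambda_0,\lambda_1)>\sum_l\alpha_l+k\alpha_1$.*
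3. *If $d=2$ and $\lambda_1\ge\alpha_2$, then $\rho_0$ is bounded on compact subsets of $K\setminus\{0\}$.*

Parts 1 and 3 contain the two conjectures of [BHLM2]. Sufficiency in part 2 was proved in [BB].

**Theorem F.** *Let $u_j(z)=(-a+\mathrm i)(z-j)$ on $\mathbb C$, where $a>0$ and $r=e^{-\pi a}$ is transcendental. For all rates, the singular support of $\rho$ is*
$$\Sigma=\{\varphi_j^t(x):x\in J,\ 0\le t\le\pi,\ j=0,1\},\qquad J=\Big\{(1+r)\sum_{n\ge0}c_n(-r)^n:c_n\in\{0,1\}\Big\}.$$
*If $r<1/2$, then $J$ is a Cantor set. If $r>1/2$, then $\Sigma=K$.*

Malrieu's example is $a=1$, and $e^{-\pi}$ is transcendental by Gelfond's theorem. For $r>1/2$, every $\operatorname{Sing}_k$ is null but their union is dense in $K$. So one cannot take $k=\infty$ in Theorem B.

### Notation

Let $P_if=\operatorname{div}(u_if)+\lambda_if$ and $S_i^t=e^{-tP_i}$. Explicitly,
$$(S_i^tf)(\varphi_i^tx)=a_i^t(x)f(x),\qquad a_i^t(x)=\exp\Big(-\int_0^t(\lambda_i+\operatorname{div}u_i)(\varphi_i^\tau x)\,d\tau\Big).$$
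Stationarity means $P_i\mu_i=f_i$, where $f_i=\sum_{j\ne i}\lambda_{ji}\mu_j$. Hence
$$\mu_i=S_i^T\mu_i+\int_0^TS_i^tf_i\,dt\qquad(T\in\mathbb R).\tag{1}$$
It follows that $K$ is forward invariant under every flow and is the support of every $\mu_i$.

The spaces $W^{s,p}$, $1<p<\infty$, are Bessel potential spaces, and $H^s=W^{s,2}$. We use complex interpolation, Sobolev embedding and the standard pseudodifferential calculus on them. We write $\Delta_m$ for a smooth Littlewood–Paley projection to frequencies in $[2^{m-1},2^{m+1}]$.

## 2. Each switch gains regularity

The lemmas of this section are versions of the smoothing theorem of Christ, Nagel, Stein and Wainger [CNSW]. We prove them by their method, in the form we need.

**Lemma 1.** *Let $v_1,\dots,v_r$ satisfy the bracket condition on a compact set $L$. For $t\in\mathbb R^n$, let $\Phi^t$ be the map that follows these fields cyclically for times $t_1,\dots,t_n$. For each sufficiently large $n$ there are $\delta,\epsilon>0$ with the following property. If $w(x,t)$ is bounded, vanishes outside $L\times[-\delta,\delta]^n$, and is uniformly Lipschitz in $t$, then*
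$$\mathcal Tf(x)=\int w(x,t)f(\Phi^tx)\,dt$$
*is bounded from $H^{-\epsilon}$ to $L^2$.*

*Proof.* By compactness we may work in a chart near a point $x_0\in L$. Choose brackets $Y_1,\dots,Y_d$, of lengths $\ell_j$, that are independent at $x_0$. Iterated commutators of the time-$(\pm\tau)$ flows give maps
$$C_j(\tau)x=x+\tau^{\ell_j}Y_j(x)+O(\tau^{\ell_j+1}).$$
The Jacobian determinant of $(\tau_1,\dots,\tau_d)\mapsto C_d(\tau_d)\cdots C_1(\tau_1)x_0$ is
$$\prod_j\ell_j\tau_j^{\ell_j-1}\,\big(\det(Y_1,\dots,Y_d)(x_0)+O(|\tau|)\big),$$
which vanishes only to finite order at $0$.

For large $n$, this map is the restriction of $t\mapsto\Phi^tx_0$ to a linear subspace. By the Cauchy–Binet formula, some $d\times d$ minor $J(x,t)$ of $\partial_t\Phi^tx$ has a nonzero directional $t$-derivative of some order at $(x_0,0)$. The one-dimensional sublevel set estimate then gives, for $x$ near $x_0$ and small $\delta$,
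$$|\{t\in[-\delta,\delta]^n:|J(x,t)|\le\eta\}|\le C\eta^c.\tag{2}$$

Use a smooth cutoff in $J/\eta$ to write $\mathcal T=\mathcal T'+\mathcal T''$, with $|J|\le2\eta$ in the first part and $|J|\ge\eta$ in the second. Cauchy–Schwarz and (2) give $\|\mathcal T'f\|_2\le C\eta^{c/2}\|f\|_2$.

By Cramer's rule, $(\partial_mg)(\Phi^tx)$ is $J^{-1}$ times a smooth linear combination of the $\partial_{t_l}[g(\Phi^tx)]$. One integration by parts gives $\|\mathcal T''\partial_mg\|_2\le C\eta^{-2}\|g\|_2$. Thus
$$\|\mathcal Tf\|_2\le C\eta^{c/2}\|f\|_2+C\eta^{-2}\|f\|_{H^{-1}}.$$
Apply this to $\Delta_mf$ with $\eta=2^{-m/4}$, and sum over $m$. ∎

An *average along* a vector field with flow $\varphi$ is an operator
$$Af(x)=\int_a^bw(x,t)f(\varphi^tx)\,dt,\qquad w\in C^\infty(M\times[a,b]).$$
The weight need not vanish at the endpoints. Averages are bounded on every $W^{s,p}$, and their adjoints are averages.

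**Lemma 2.** *Let $u,v$ satisfy the bracket condition on a compact set $L$. There is $\epsilon_0>0$ such that, for all averages $A$ along $u$ and $B$ along $v$, and all smooth $\chi$ supported in $L$,*
$$A\chi B:W^{s,p}\to W^{s+\epsilon(p),p},\qquad \epsilon(p)=\epsilon_0\min(1/p,\,1-1/p),$$
*is bounded for all $s\in\mathbb R$ and $1<p<\infty$.*

*Proof.* Absorb $\chi$ into $B$. Take $n=2m$, $\delta$ and $\epsilon$ from Lemma 1 for the pair $v,u$. Subdivide both time intervals, and factor out diffeomorphisms on the left of $A$ and on the right of $B$. We may then assume that both intervals start at $0$ and have length at most $\delta$.

Each of $\mathcal A=A^*A$ and $\mathcal B=BB^*$ involves two times, and the flow depends only on their difference. Integrating out the other variable leaves a Lipschitz weight on $M\times\mathbb R$, supported in $|t|\le\delta$. The weight of $\mathcal B$ vanishes for $x\notin L$. So Lemma 1 applies to $(\mathcal B\mathcal A)^m$.

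Put $V=AB$. Then $(VV^*)^{m+1}=A(\mathcal B\mathcal A)^m\mathcal BA^*$ maps $H^{-\epsilon}$ to $L^2$. If $\|f\|_2=1$ and $f$ has frequency about $2^l$, the spectral theorem and Jensen's inequality give
$$\|V^*f\|_2^{2(m+1)}\le\langle(VV^*)^{m+1}f,f\rangle\le C2^{-l\epsilon}.$$
Summing over dyadic pieces and taking adjoints gives $V:L^2\to H^{\epsilon_0}$, with $\epsilon_0=\epsilon/(2m+3)$. Finally, interpolate this bound, with weight $\min(1/p,1-1/p)$, against boundedness on a suitable $W^{s',q}$. ∎

Under (H), fix a compact neighbourhood $L$ of $K$ on which every pair satisfies the bracket condition, and fix one $\epsilon_0$ that works for all pairs.

## 3. Proof of Theorem A

Take $T$ large, and a cutoff $0\le\chi\le1$ that is supported in $L$ and equals $1$ near $K$. Put
$$F_i=S_i^T\chi,\qquad G_i=\sum_{n\ge0}F_i^n,\qquad A_i=\int_0^TS_i^t\,dt.$$
On measures and on $L^1$ we have $\|F_i\|\le1/2$. On measures supported in $K$, $F_i$ equals $S_i^T$ and commutes with $A_i$. So (1) gives $\mu_i=G_iA_if_i=A_iG_if_i$, and hence
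$$\mu_i=\sum_{j\ne i}G_i\,(A_i\chi\lambda_{ji}A_j)\,G_jf_j.\tag{3}$$
The middle factor is smoothing, and each outer factor involves only one flow.

**The bootstrap.** Let $\Omega$ be the set of pairs $(s,1/p)$ for which every $F_i$ has spectral radius less than $1$ on $W^{s,p}$. The $G_i$ are bounded on these spaces. By interpolation, $\Omega$ is convex.

If $\mu\in W^{s,p}$ at one point of $\Omega$, then this holds at every point of $\Omega$. To see this, join two points by a segment. Along it, $\epsilon(p)$ is bounded below. By (3), Lemma 2 and Sobolev embedding, membership at one point of the segment implies membership at all its points within a fixed distance.

The chain rule and duality also show that, for each integer $j$, the spectral radius of $F_i$ on $W^{j,p}$ is bounded independently of $p$.

**Part 1.** For $p$ near $1$ we have $\|F_i\|_{L^p}\le3/4$. Interpolating with $W^{\pm1,p}$ gives $\theta>0$ such that $(\pm\theta,1/p)\in\Omega$ for all $p$ near $1$. Every finite measure lies in $W^{-\theta,p}$ once $d(1-1/p)<\theta$. Hence $\mu\in W^{\theta,p}$.

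**Part 2.** Condition $(C_k)$ implies $(C_l)$ for $0\le l\le k$. This is clear for those $\nu$ with $\Lambda(\nu)<0$. For the others, $\int\operatorname{div}u_i\,d\nu$ is the sum of the exponents and is nonnegative.

The functions $\log\big(a_i^t(x)\|D\varphi_i^t(x)^{-1}\|^l\big)$ are continuous and subadditive. By Schreiber's theorem [Sc], their uniform growth rate on $K$ is the maximum of their growth rates over ergodic measures. This maximum is negative. We can therefore choose $T$, and then $\chi$, so that
$$\chi\,a_i^T\,\|(D\varphi_i^T)^{-1}\|^l\le\tfrac12\quad\text{on }M,\qquad0\le l\le k.$$
The case $l=0$ and the $L^1$ bound give $\|F_i\|_{L^p}\le1/2$ for all $p$. For $l\le k$, the chain rule gives
$$|\nabla^lF_if|(\varphi_i^Tx)\le\tfrac12|\nabla^lf|(x)+C\sum_{j<l}|\nabla^jf|(x).$$
Put $|f|_k=\sum_{l\le k}\eta^l|\nabla^lf|$ with $\eta$ small. Then $|F_if|_k\circ\varphi_i^T\le\frac23|f|_k$. So the spectral radius on $W^{k,p}$ is at most $\frac23\|\det D\varphi_i^T\|_\infty^{1/p}$, which is at most $3/4$ for large $p$.

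By interpolation there is $\theta>0$ such that $(-\theta,1/p)\in\Omega$ for all $p$, and $(k+2\theta,1/p)\in\Omega$ for all large $p$. Start the bootstrap with $p$ near $1$. It gives $\rho\in W^{k+2\theta,p}\subset C^{k,\theta}$ for large $p$.

**Part 3.** Choose $y\in\operatorname{supp}\nu\cap\operatorname{int}K$ and $j\ne i$. We first show, by the usual submersion argument, that $\rho_j\ge c>0$ on an open neighbourhood $V$ of $y$.

Let $\Phi^t$ be a long alternating composition of $\varphi_i$ and $\varphi_j$, ending with $\varphi_j$. By (2) for the reversed fields, $t\mapsto(\Phi^t)^{-1}y$ is a submersion at some arbitrarily small $t^*$ with positive entries. Then $x=(\Phi^{t^*})^{-1}y$ lies in $K$, and $t\mapsto\Phi^tx$ is a submersion at $t^*$. Iterating (1) gives $\mu_j\ge c\int\Phi^t_*\mu_l\,dt$ for some $l$, where the integral is over a neighbourhood of $t^*$. Since $x\in\operatorname{supp}\mu_l$, the lower bound follows from the implicit function theorem.

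By (1), $\rho_i\ge cH$ almost everywhere, where
$$H(x)=\int_0^\infty\mathbf 1_V(\varphi_i^{-t}x)\exp\Big(-\int_0^t(\lambda_i+\operatorname{div}u_i)(\varphi_i^{-\tau}x)\,d\tau\Big)dt.$$
Let $V'\Subset V$ be a neighbourhood of $y$. For $\nu$-almost every $x\in V'$, the backward orbit returns to $V'$ at arbitrarily large times at which the inner integral is at most $1$. This follows from Birkhoff's theorem when the mean is negative, and from Atkinson's recurrence theorem [At] when it is zero. Thus $H(x)=\infty$. Since $H$ is lower semicontinuous, $\rho_i$ is essentially unbounded. ∎

*Remark.* If $\nu$ is carried by a hyperbolic periodic orbit, then $H=\infty$ on its whole unstable manifold. For a transitive Anosov flow that manifold is dense. So Theorem B(3) needs some hypothesis on the individual flows.

## 4. Proof of Theorem B

Fix $p>1$ so close to $1$ that $\rho\in L^p$ and $\|S_i^t\|_{L^p}\le e^{-ct}$ for $t\ge0$, with $c>0$. Write $\epsilon=\epsilon(p)$. For $\zeta\in T^*M\setminus0$, define
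$$\sigma_f(\zeta)=\sup\{s: f=g+r,\ g\in W^{s,p},\ \zeta\notin WF(r)\}.$$
Put $\sigma_i=\sigma_{\rho_i}$ and $\sigma=\min_i\sigma_i$. These functions are homogeneous of degree zero, lower semicontinuous and nonnegative. They are infinite off $K$.

If $\sigma_f>s$ on a closed cone, a microlocal partition of unity gives one decomposition that works on the whole cone. In particular, over each point of $\operatorname{Sing}_k$ there is a covector with $\sigma\le k+d$. Elliptic regularity for $P_i\rho_i=f_i$ gives
$$\sigma_i(\zeta)\ge\sigma(\zeta)+1\quad\text{if }h_i(\zeta)\ne0.\tag{4}$$

### 4.1 Propagation with a gain

**Lemma 3.** *Let $T\in\mathbb R$, and let $s_0$ be the minimum of $\sigma(\tilde\varphi_i^{-t}\zeta)$ for $t$ between $0$ and $T$. Then $\sigma_{\rho_i-S_i^T\rho_i}(\zeta)\ge s_0+\epsilon$. Consequently*
$$\sigma_i(\zeta)\ge\min\{\sigma_i(\tilde\varphi_i^{-T}\zeta),\ s_0+\epsilon\}.\tag{5}$$

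*Proof.* Averaging (1) over times in $[0,\eta]$ gives
$$\rho_j=\frac1\eta\int_0^\eta S_j^t\rho_j\,dt+\int_0^\eta(1-t/\eta)S_j^tf_j\,dt.$$
Substitute this into $\rho_i-S_i^T\rho_i=\int_0^TS_i^tf_i\,dt$. The result is a sum of terms $A\chi B\rho_l$, where $A$ is an average along $u_i$ and $B$ is an average along some $u_j$ with $j\ne i$.

Let $s<s_0$. For small $\eta$, lower semicontinuity gives $\sigma>s$ on the compact set
$$Z=\{\tilde\varphi_j^{-t'}\tilde\varphi_i^{-t}\zeta:\ t\text{ between }0\text{ and }T,\ 0\le t'\le\eta\}.$$
Write $\rho_l=g+r$ with $g\in W^{s,p}$ and $WF(r)\cap Z=\emptyset$. Then $\zeta\notin WF(A\chi Br)$, while $A\chi Bg\in W^{s+\epsilon,p}$ by Lemma 2. ∎

**Lemma 4.** *If $\sigma(\zeta)=s<\infty$, then $\zeta$ is the end of an extremal over $K$, defined on $(-\infty,0]$, with at most $s/\epsilon$ switches. If its initial infinite arc has type $i$, then $\sigma_i\le s$ along that arc.*

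*Proof.* Choose $i$ with $\sigma_i(\zeta)=s$. By (4), $h_i(\zeta)=0$. Follow $\tilde\varphi_i$ backwards. If the orbit contains a point with $\sigma\le s-\epsilon$, restart the procedure there. Otherwise $s_0+\epsilon>s$ in (5) for every $T>0$, so $\sigma_i\le s$ on the entire backward orbit.

Since $\sigma\ge0$, there are at most $s/\epsilon$ restarts. The infinite arc lies over $K$ because $\sigma$ is finite on it. The later arcs lie over $K$ by forward invariance. ∎

This proves Theorem B(1).

### 4.2 The initial arc is bounded

Assume (N). Fix $i$ and write $\zeta(t)=\tilde\varphi_i^t\zeta$. Let $Y_i$ be the set of nonzero covectors over $K$ with $h_i=0$ and bounded forward orbit. The next lemma is a quasi-hyperbolicity argument of the kind used in [SS, Mañ].

**Lemma 5.** *The cone $Y_i$ is closed in $T^*M\setminus0$. For $t\ge0$ and $\zeta(-t)$ over $K$, the following hold.*

1. *If $\zeta$ lies in a certain fixed conic neighbourhood of $Y_i$, then $|\zeta(-t)|\ge ce^{ct}|\zeta|$.*
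2. *For every conic neighbourhood $\mathcal V$ of $Y_i$ there is $R$ such that $|\zeta(-t)|\ge R|\zeta|$ implies $\zeta(-t)\in\mathcal V$.*

*Proof.* There is $T$ such that, whenever $\zeta(-T)$ lies over $K$,
$$|\zeta|\le\tfrac12\max_{|t|\le T}|\zeta(t)|+T|h_i(\zeta)|.$$
Otherwise a limit of unit covectors would have a bounded complete orbit in $\{h_i=0\}$ over $K$, contrary to (N).

Let $e^{cT}=3/2$. We claim that every orbit segment over $K$ satisfies
$$|\zeta(t)|\le C\big(e^{-c(t-a)}|\zeta(a)|+e^{-c(b-t)}|\zeta(b)|+|h_i(\zeta)|\big),\qquad a\le t\le b.\tag{6}$$
Let $\kappa$ be the maximum ratio of $|\zeta(t)|$ to the bracket. If it is attained within time $T$ of an endpoint, it is bounded by a constant. Otherwise the preceding inequality gives $\kappa\le\frac34\kappa+T$. This proves (6).

Letting $b\to\infty$ gives $|\zeta(t)|\le Ce^{-ct}|\zeta|$ on $Y_i$, so $Y_i$ is closed.

For (1), apply (6) at time $0$ on $[-t,b]$, with $b$ large and fixed. Near $Y_i$ the last two terms contribute at most $|\zeta|/2$.

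For (2), suppose that unit covectors $\eta_n$ over $K$ satisfy $|\eta_n(t_n)|\to0$ with $t_n\ge0$. Then $t_n\to\infty$ and $h_i(\eta_n)\to0$. By (6), every limit point of $\eta_n$ lies in $Y_i$. ∎

The next lemma is a radial source estimate, as in [DZ]. We prove it dyadically, in the spirit of [BaT].

**Lemma 6.** *If $\sigma\ge s_0$ on $Y_i$, where $0\le s_0<\infty$, then $\sigma_i\ge s_0+\epsilon$ on $Y_i$.*

*Proof.* Fix $0<s<s_0+\epsilon$. The open cone $\mathcal V=\{\sigma>s-\epsilon\}$ contains $Y_i$ and every covector not over $K$. It therefore contains all backward orbits from $Y_i$. By Lemma 5 for large times and continuity for bounded times, it contains all backward orbits from a small closed conic neighbourhood $\mathcal N$ of $Y_i$. We take $\mathcal N$ inside the neighbourhood of Lemma 5(1).

Choose an order-zero pseudodifferential operator $\Pi$, microsupported in $\mathcal N$ and microlocally equal to the identity on an open cone $\mathcal N'\supset Y_i$. The sequence $b_m=\|\Delta_m\Pi\rho_i\|_p$ is bounded. By Lemma 3,
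$$\Pi(\rho_i-S_i^T\rho_i)\in W^{s,p}\quad\text{for every }T>0.$$

Let $T$ be large. By Lemma 5, if $\zeta\in\mathcal N$ and $\zeta(-T)$ lies over $K$, then
$$\zeta(-T)\in\mathcal N',\qquad 8|\zeta|<|\zeta(-T)|<e^{CT}|\zeta|.$$
By compactness this remains true with $K$ replaced by the support of a cutoff $0\le\chi_T\le1$ that equals $1$ near $K$. Invariance of the calculus under the diffeomorphism $\varphi_i^T$ now gives
$$\Delta_m\Pi S_i^T\chi_T=\Delta_m\Pi S_i^T\chi_T\sum_{m\le l\le m+C'T}\Delta_l\Pi+O_T(2^{-mN})$$
as operators on $L^p$, for every $N$. Since $\chi_T\rho_i=\rho_i$, we obtain
$$b_m\le C(1+T)e^{-cT}\sup_{l\ge m}b_l+C_T2^{-ms},$$
with $C$ independent of $T$. Choose $T$ so that the first coefficient is at most $1/2$. Taking suprema gives $\sup_{l\ge m}b_l\le2C_T2^{-ms}$. Thus $\sigma_i\ge s$ on $Y_i$. ∎

*Proof of Theorem B(2).* Let $s_*$ be the minimum of $\sigma$ on $\bigcup_jY_j$. Suppose that it is finite and attained at $\zeta\in Y_j$. Apply Lemma 4 to $\zeta$.

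The resulting extremal is unbounded, since otherwise appending the forward $\tilde\varphi_j$-orbit of $\zeta$ would contradict (N). If its initial arc has type $i$, Lemma 5(2) shows that the directions of that arc accumulate on $Y_i$. Lower semicontinuity gives $\min_{Y_i}\sigma_i\le s_*$, contradicting Lemma 6.

Hence $\sigma=\infty$ on every $Y_i$. No initial arc supplied by Lemma 4 can then accumulate on $Y_i$. By Lemma 5(2), all such arcs are bounded. ∎

*Proof of Theorem B(3).* In case (b), the initial arc lies over the unstable manifold $W=W^u(\gamma)$ of one of the finitely many equilibria or periodic orbits of some $u_i$. A vector tangent to $W$ is the sum of a multiple of $u_i$ and a vector that tends to zero in backward time. Pairings with covectors are preserved by the flow. So a backward bounded covector with $h_i=0$ annihilates $TW$.

In case (a), the initial arc lies over one of finitely many points, and we let $W$ be that point.

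In both cases, let $i_1,\dots,i_n$ be the types of the later arcs. The final covector annihilates the range of the differential of
$$W\times\mathbb R^n\to M,\qquad(y,t)\mapsto\varphi_{i_n}^{t_n}\cdots\varphi_{i_1}^{t_1}y.$$
So $\operatorname{Sing}_k$ lies in the set of critical values of finitely many smooth maps. Sard's theorem completes the proof. ∎

## 5. Proof of Theorem C

Morse–Smale fields form an open set [PdM], and (H) is open and dense [Lo]. Let $\mathcal U_n$ be the set of tuples that have no bounded extremal on $\mathbb R$ with at most $n$ switches. It suffices to show that $\mathcal U_n$ is open, and dense among Morse–Smale tuples.

For openness, take a convergent sequence of tuples outside $\mathcal U_n$. Scale and translate their extremals so that $\sup|\zeta|=1$ and $|\zeta(0)|\ge1/2$. Along a subsequence, the types are constant and the switching times converge in $[-\infty,\infty]$. A further subsequence converges to a bounded extremal with at most $n$ switches.

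For density we use a variant of Sard's theorem.

**Lemma 7.** *Let $F(\theta,z)\in\mathbb R^d$ be smooth, with finite-dimensional variables. For almost every $\theta$, at every zero of $F(\theta,\cdot)$, the range of $\partial_\theta F$ lies in the range of $\partial_zF$.*

*Proof.* Suppose that the inclusion fails at a zero where $DF$ has rank $r$. Choose $r$ components $F'$ of $F$ with independent differentials there. The regular zeros of $F'$ form a manifold. Since $\operatorname{rank}\partial_zF'<r$, our point is a critical point of the projection of that manifold to $\theta$. Apply Sard's theorem to each of the finitely many choices of $F'$. ∎

Fix a Morse–Smale tuple. Choose a finite-dimensional space of vector fields that can take arbitrary values at any $n$ distinct points. Tangential projections of polynomial fields in an embedding of $M$ will do. For small $\theta_i$ in this space, set $g_i(x)=\exp_x\theta_i(x)$, and replace $u_i$ by $(g_i)_*u_i$.

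Consider an extremal of the perturbed system with types $i_0,\dots,i_m$, where $1\le m\le n$. Let its switching covectors be $\zeta_1,\dots,\zeta_m$, over the points $z_1,\dots,z_m$. Suppose that $\zeta_1$ is conormal to $g_{i_0}W^-$ and $\zeta_m$ is conormal to $g_{i_m}W^+$. Here $W^-$ and $W^+$ are equilibria, periodic orbits, or stable or unstable manifolds, of $u_{i_0}$ and $u_{i_m}$ respectively.

This extremal gives a solution $(y,t,y')\in W^-\times\mathbb R^{m-1}\times W^+$ of
$$\Gamma_m\varphi_{i_{m-1}}^{t_{m-1}}\Gamma_{m-1}\cdots\varphi_{i_1}^{t_1}\Gamma_1y=y',\qquad \Gamma_l=g_{i_l}^{-1}g_{i_{l-1}}.$$
It also gives a covector annihilating the derivative of this equation in $(y,t,y')$. Apply Lemma 7, in countably many charts, to all these equations. For almost every $\theta$, the covector also annihilates the derivative in $\theta$:
$$\sum_{l=1}^m\langle\zeta_l,\ w_{i_{l-1}}(z_l)-w_{i_l}(z_l)\rangle=0,\qquad w_i=\dot g_i\circ g_i^{-1}.$$
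The $w_i$ can take arbitrary values at the distinct points among the $z_l$. This gives the following *balance law*.

> For every type $i$ and point $z$, the sum of the covectors with which the extremal enters type $i$ at $z$ equals the sum of those with which it leaves type $i$ at $z$.

Fix such a $\theta$. Suppose that there is a bounded extremal on $\mathbb R$ with at most $n$ switches, and take one with the fewest switches. As in the proof of Theorem B(3), its first arc is conormal to an unstable manifold, and its last arc is conormal to a stable manifold. Morse–Smale transversality excludes zero switches, so the balance law applies.

Let the first arc have type $i$, and let it lie on the orbit $\tilde O$ of $\tilde\varphi_i$, over the orbit $O$ of $\varphi_i$. No later arc of type $i$ lies on $\tilde O$, since following $\tilde O$ directly to that arc would save switches. There are three cases.

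- *$O$ is neither an equilibrium nor periodic.* Transport the balance relations at points of $O$ to one fibre, and add them. Every finite arc cancels. The first arc can only be cancelled by the last, which must then have type $i$ and lie on $\tilde O$.
- *$O$ is an equilibrium or periodic, and carries no later arc of type $i$.* Balance at $z_1$ gives $\zeta_1=0$.
- *$O$ is an equilibrium or periodic, and carries a later arc of type $i$.* Stop the extremal on the first such arc. Covectors over $O$ with $h_i=0$ are conormal to $O$, so the balance law applies to this shorter extremal. It says that the later arc begins at $\zeta_1\in\tilde O$.

Each case is a contradiction. So the perturbed tuple lies in $\mathcal U_n$. ∎

## 6. Proof of Theorem D

The set $D$ is forward invariant under $\bar\varphi$, by the Trotter formula. Choose an open set $U\supset D^Q$ with the bracket condition on $\overline U$. Take a smooth $\psi$ that equals $2$ off $U$ and vanishes near $D^Q$. Put $G=\int_0^T\psi\circ\bar\varphi^t\,dt$.

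For large $T$ we have $\bar uG=\psi\circ\bar\varphi^T-\psi=-2$ on $D\setminus U$. So there is a neighbourhood $D'$ of $D$ with
$$\bar uG\le-1\quad\text{on }D'\setminus U.\tag{7}$$
This inequality and all the constants below can be taken uniform for rate matrices near $Q$.

Write $\mu_i=\pi_iv_i$. Then $\operatorname{div}(u_iv_i)=\lambda(Q^*v)_i$, where $Q^*$ is the adjoint in $\ell^2(\pi)$. We use the norm of $L^2(M;\ell^2(\pi))$ and write $\bar w=\sum\pi_iw_i$. The matrix $Q^*$ kills constants, and irreducibility gives $-\langle Q^*w,w\rangle\ge c\|w-\bar w\|^2$.

Fix $s>k+d/2$ and suppose that $v\notin H^s$. For a large fixed $N$ and a number $m$ to be chosen, put
$$B_\eta=(1-\Delta)^{s/2}(1-\eta\Delta)^{-N},\qquad w=\frac{e^{mG}B_\eta v}{\|e^{mG}B_\eta v\|}\in H^1.$$
Below, $o(1)$ refers to $\eta\to0$ with $\lambda$ fixed. The denominator tends to infinity. Hence $w\to0$ in every Sobolev space of negative order. By pseudolocality, $w\to0$ in $L^2(M\setminus D')$ as well.

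The operators $B_\eta(u_i+\operatorname{div}u_i)B_\eta^{-1}-u_i$ form a bounded family of pseudodifferential operators of order $0$. Conjugating by $e^{mG}$ changes them by a bounded family of order $-1$. Therefore
$$u_iw_i-m(u_iG)w_i+r_i=\lambda(Q^*w)_i,\qquad\|r\|\le C_s+o(1),\tag{8}$$
with $C_s$ independent of $m$ and $\lambda$. Pairing with $w$, and enlarging $C_s$, gives
$$c\lambda\|w-\bar w\|^2-m\sum_i\pi_i\int(u_iG)w_i^2\le C_s+o(1).\tag{9}$$

Fix $m=C_s+1$. By (9), $\|w-\bar w\|\le C\lambda^{-1/2}$ for small $\eta$. Then (8) gives $\|u_iw_i\|_2\le C\lambda^{1/2}$. Comparing $\bar w$ with $w_i$, we get
$$\|\bar w\circ\varphi_i^t-\bar w\|_2\le C\lambda^{-1/2}\qquad(|t|\le1/\lambda).$$
The same bound follows for the compositions $\Phi^t$ of Lemma 1, applied to the whole family on $\overline U$, when $t\in[0,1/\lambda]^n$.

Average over this cube against a smooth, compactly supported probability density. By Lemma 1, the average of $\bar w\circ\Phi^t$ tends to zero in $L^2(U)$. Hence $\|\bar w\|_{L^2(U)}\le C\lambda^{-1/2}+o(1)$. Together with (7), this gives
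$$-\sum_i\pi_i\int(u_iG)w_i^2\ge1-C\lambda^{-1/2}-o(1).$$
For large $\lambda$ this contradicts (9). So $v\in H^s\subset C^k$. ∎

## 7. Proof of Theorem E

Put $b=u_1-u_0=-A\mathbf 1$. The Lie algebra contains the constant fields $A^nb$, so (H) holds by Vandermonde's determinant. Variation of constants shows that $K$ lies in the compact convex set
$$Z=\Big\{\int_0^\infty c(t)e^{tA}b\,dt:\ 0\le c\le1\Big\}.\tag{10}$$

**Part 1.** An extremal from Theorem B(1) initially sits at an equilibrium. Its endpoint $x$ has the form (10), where $c(t)\in\{0,1\}$ is its type at time $-t$. If $\xi$ is its final covector, the jumps of $c$ are zeros of $h_1-h_0=\langle\xi,e^{tA}b\rangle$.

A nonzero combination of $n$ distinct real exponentials has at most $n-1$ real zeros, counted with multiplicity. So $c$ has $m\le d-1$ jumps. Using $m+1$ exponentials, choose $\eta\ne0$ so that $\langle\eta,e^{tA}b\rangle$ vanishes at these jumps. These zeros are simple, and there are no others.

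After a change of sign, this function is positive where $c=1$ and negative where $c=0$. Thus $x$ maximizes $\langle\eta,\cdot\rangle$ on $Z$, and $x\notin\operatorname{int}K$.

**Part 2.** Sufficiency is Theorem A(2). Conversely, let $\rho\in C^k$. Since $\rho_0$ vanishes for $x_1\le0$, we have $\rho_0=o(x_1^k)$ uniformly as $x_1\downarrow0$. Choose $x$ with $\rho_0(x)>0$. By (1),
$$e^{(\sum\alpha_l-\lambda_0)t}\rho_0(x)\le\rho_0(e^{tA}x)=o(e^{-k\alpha_1t}).$$
So $\lambda_0>\sum\alpha_l+k\alpha_1$. The argument for $\lambda_1$ is symmetric.

**Part 3.** Put $\gamma=\alpha_1/\alpha_2$, $X=1-x_1$ and $Y=1-x_2$. We use two facts from [BHLM2]:

- $K=\{0\le Y\le1,\ Y^\gamma\le X\le1-(1-Y)^\gamma\}$. In particular, $X\le\gamma Y$ on $K$.
- The $x_2$-marginal of $\rho_j$ is a constant times $x_2^{\lambda_0/\alpha_2-1+j}\,Y^{\lambda_1/\alpha_2-j}$.

The current $\mathcal J=u_0\rho_0+u_1\rho_1$ is divergence free. Its stream function $\psi(x)=\int_{-\infty}^{x_1}\mathcal J_2(y,x_2)\,dy$ is smooth in $\operatorname{int}K$, by Part 1. It satisfies
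$$u_0\psi=\alpha_1\alpha_2(X-Y)\rho_1,\qquad|\psi|\le Cx_2^{\lambda_0/\alpha_2}Y.$$
The inequality uses the marginals and $\lambda_1\ge\alpha_2$.

Along a $u_0$-orbit in $\operatorname{int}K$, $Y$ increases, and $X-Y$ changes sign once, at some height $Y=q$. The function $\psi$ is monotone on each side of this crossing. It is $O(q)$ up to the crossing, and it tends to $0$ afterwards. Hence
$$\int|X-Y|\,\rho_1\,dt\le Cq$$
along the orbit. Conservation of $x_1/x_2^\gamma$, together with $x_1\le1$, gives $(1-Y)^\gamma\le(1-q)^{\gamma-1}$. So $Y\ge(1-1/\gamma)q$ on the orbit. For every $\kappa>0$ it follows that
$$\int_{\{|X-Y|\ge\kappa Y\}}\rho_1\,dt\le C/\kappa,\tag{11}$$
uniformly over orbits.

Let $R_j=\int_0^\infty S_j^t\,dt$, so that $\rho_j=\lambda_{1-j}R_j\rho_{1-j}$. For large $N$ put
$$V=\{x\in\operatorname{int}K:\ X\ge Y/2,\ X\ge NY^\gamma\}.$$
This set shrinks to the point $(1,1)$ as $N\to\infty$.

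Fix $N$ and $\delta>0$. For small $\kappa$, the points of $\operatorname{int}K\setminus V$ with $x_2\ge\delta$ and $|X-Y|<\kappa Y$ lie in a compact subset of $\operatorname{int}K$, where $\rho_1$ is bounded. Backward $u_0$-orbits from $\{x_2\ge\delta\}$ leave $K$ in bounded time. With (11), this shows that $F=\lambda_1R_0(\mathbf 1_{V^c}\rho_1)$ is bounded on $\{x_2\ge\delta\}$.

Along backward $u_1$-orbits, $X/Y^\gamma$ is constant and $X/Y$ grows exponentially. So an orbit from $V$ stays in $V$ until it leaves $\operatorname{int}K$, which takes time at most $\log(2\gamma)/(\alpha_1-\alpha_2)$. Therefore
$$\rho_0=F+\lambda_0\lambda_1R_0\mathbf 1_VR_1\mathbf 1_V\rho_0.$$
On both $L^1$ and $L^\infty$, the operator $\mathbf 1_VR_1\mathbf 1_V$ is bounded uniformly in $N$, while $\mathbf 1_VR_0\mathbf 1_V$ has norm $O(\operatorname{diam}V)$. For large $N$, a Neumann series shows that $\mathbf 1_V\rho_0$ is bounded. The last identity then bounds $\rho_0$ on $\{x_2\ge\delta\}$. ∎

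## 8. Proof of Theorem F

Condition (H) holds because $u_1-u_0$ and $[u_0,u_1]$ are independent constant fields. Call a covector *singular* if $\sigma<\infty$, and *regular* otherwise. Since $\rho$ is real, this property is unchanged by a change of sign.

**The extremals.** Up to a real factor and a time shift, the covector of an extremal is given by
$$\langle\xi(t),z\rangle=\operatorname{Im}\frac{e^{(a-\mathrm i)t}z}{\mathrm i-a}.$$
Then $h_j=\operatorname{Im}(e^{(a-\mathrm i)t}(z-j))$ and $h_1-h_0=e^{at}\sin t$. Switching is possible exactly at times in $\pi\mathbb Z$, when $z$ is real. We call these covectors *crossings*. Each crossing has four adjacent open half-turns, one incoming and one outgoing of each type. We call them its *branches*.

A half-turn of type $j$ maps $x$ to $(1+r)j-rx$. So the extremals issuing from the equilibria cross at the points of $J$ whose sequence $(c_n)$ is eventually constant. The incoming type is $c_0$. Since $r$ is transcendental, different eventually constant sequences give different points. Lemma 4 therefore has three consequences:

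- The singular support lies in $\Sigma$.
- Only countably many half-turns contain singular covectors.
- At each of these crossings, the incoming branch of type $1-c_0$ is regular.

On an open half-turn of type $j$, (4) gives $\sigma=\sigma_j$. Apply (5), in both time directions, at a point where $\sigma$ is minimal on a compact subarc. This shows that $\sigma$ is constant on the half-turn.

**Lemma 8.** *At a singular crossing, at most one branch is regular.*

*Proof.* Let $F_j(t,\cdot)$ be the image of $\mu_j$ under $z\mapsto y=\langle\xi(t),z\rangle$. Then
$$\partial_tF_j+j\,e^{at}\sin t\ \partial_yF_j=\lambda_{1-j}F_{1-j}-\lambda_jF_j.\tag{12}$$
The function $F$ is a reparametrized Radon transform of $\rho$. Microlocally, the Radon transform gains exactly half a derivative [Qu]. By the hyperbolic system (12), joint regularity of $F$ to all orders is equivalent to such regularity at a fixed time. So $F(t,\cdot)$ is $H^s$ near $y$ for every $s$ if and only if $(z,\xi(t))$ is regular for all $z$ on the line $\langle\xi(t),z\rangle=y$.

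Place the crossing at $(t,y)=(0,y_0)$. Let $s<\infty$ be the supremum of the Sobolev exponents of $F(0,\cdot)$ near $y_0$. Choose a cutoff $\psi$, equal to $1$ near $y_0$, with $\psi F(0)\in H^{s-1/8}$. Let $\tilde F$ solve (12) with this initial value. It agrees with $F$ near $(0,y_0)$. Put
$$B(t)=\int_0^te^{a\tau}\sin\tau\,d\tau,\qquad G_j(t,y)=e^{\lambda_jt}\tilde F_j(t,y+jB(t)).$$

Suppose that a branch of type $j$ is regular. In the $(t,y)$-plane, each of the countably many singular half-turns of the other type meets it at most once. Hence, for all but countably many small $t$ on that branch, $G_j(t)$ is $H^{s'}$ near $y_0$ for every $s'$.

Take the Fourier transform in $y$, with dual variable $\omega$. Then $\partial_t\hat G=\mathcal M\hat G$, where $\mathcal M$ is off-diagonal and
$$\mathcal M_{jl}=\lambda_le^{(\lambda_j-\lambda_l)t}e^{\mathrm i(j-l)\omega B(t)},\qquad l=1-j.$$
Let $\mathcal N(t)=\int_0^t\mathcal M$. Since $B(t)=t^2/2+O(t^3)$, van der Corput's lemma gives $\mathcal N=O(|\omega|^{-1/2})$, uniformly for small $t$. The propagator $U$ is bounded, and integration by parts gives
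$$U=I+\mathcal NU-\int_0^t\mathcal N\mathcal MU.$$
Thus $U=I+O(|\omega|^{-1/2})$. Because $\mathcal N\mathcal M$ is diagonal, it also follows that $U_{jl}=\mathcal N_{jl}+O(|\omega|^{-1})$. By stationary phase,
$$U_{jl}(t)=\operatorname{sgn}(t)\,c_j^\pm|\omega|^{-1/2}+O_t(|\omega|^{-1})\quad\text{as }\omega\to\pm\infty,\qquad c_j^\pm\ne0.\tag{13}$$

The first estimate on $U$ gives $G_j(t)-G_j(0)\in H^{s+3/8}$. So a regular branch of type $j$ forces $F_j(0)$ to be $H^{s+3/8}$ near $y_0$. By the definition of $s$, this cannot happen for both types.

Suppose that both branches of type $j$ are regular. Shrink $\psi$ so that $G_j(0)\in H^{s+3/8}$, and choose admissible times $t'<0<t$. By (13),
$$G_j(t)-G_j(t')=\mathcal E\,G_l(0)\mod H^{s+7/8},$$
where $\mathcal E$ is an elliptic multiplier of order $-1/2$. Elliptic regularity makes $G_l(0)$ of class $H^{s+3/8}$ near $y_0$. This again contradicts the definition of $s$. ∎

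**Conclusion.** There is at least one singular covector. Indeed, (12) gives
$$|\hat\mu(\omega\xi(t))|\ge e^{-Ct}|\hat\mu(\omega\xi(0))|\qquad(t\ge0),$$
and the right side is nonzero for small $\omega\ne0$. Since $|\xi(t)|=e^{at}|\xi(0)|$, the Fourier transform of $\mu$ does not decay rapidly.

By Lemma 4, the constant arc at some equilibrium $j$ is singular. Now follow the extremals issuing from $j$. By lower semicontinuity, a singular incoming branch makes its crossing singular. The other incoming branch is regular, so Lemma 8 makes both outgoing branches singular. By induction, all extremals issuing from $j$ are singular. Their projections are dense in $\Sigma$, so the singular support equals $\Sigma$.

For $r<1/2$, the two contractions $x\mapsto(1+r)j-rx$ map the interval $[-r/(1-r),\,1/(1-r)]$ onto disjoint subintervals. So $J$ is a Cantor set.

For $r>1/2$, the two images cover this interval, so it equals $J$. The inclusion $K\subset Z$ from (10) holds here too, with $A=-a+\mathrm i$. Maximizing linear functionals shows that $\partial Z$ is the closed curve that switches at every crossing. It consists of the $u_0$ half-turn from $1/(1-r)$ and the $u_1$ half-turn from $-r/(1-r)$. Their homothetic copies, centred at $0$ and $1$ respectively, are half-turns from $J$ and fill $Z$. Hence $K\subset Z\subset\Sigma\subset K$. ∎
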